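\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ep}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathbb V}
\newcommand{\N}{\mathsf N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\fz}{\mathfrak z}
\newcommand{\bs}{\mathbf s}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\hol}{\mathrm{hol}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\sd}{sd}
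\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\cosk}{cosk}

\begin{document}

\title{Lie II and Lie III theorems for Lie $\infty$-algebroids\\ via finite-dimensional higher groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every Lie $\infty$-algebroid of finite type, over any base, is integrated by a finite-dimensional Lie $\infty$-groupoid with weakly contractible source fibres. For a Lie $n$-algebroid, truncation gives a source-$k$-connected Lie $k$-groupoid for every $k>n$, and an integrating Lie $n$-groupoid exists exactly when the monodromy is uniformly discrete. Finally, for $1\le k\le\infty$, infinitesimal morphisms from a source-$k$-connected Lie $\infty$-groupoid to a Lie $k$-groupoid integrate, uniquely up to homotopy. The case $n=1$, $k=2$ is Zhu's Lie II theorem.
\end{abstract}

\tableofcontents

\section{Introduction}

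Lie's second and third theorems say that morphisms of Lie algebras lift to simply connected Lie groups, and that such a group always exists. We prove both theorems for Lie $\infty$-algebroids. A \emph{Lie $\infty$-algebroid} (or NQ-manifold) $A$ over a manifold $M$ is a sequence of vector bundles $A_1,A_2,\dots$ of finite rank, with a differential $Q$ on the graded commutative algebra
\[ C(A)=\Gamma\Big(\mathrm{Sym}\bigoplus\nolimits_{j\ge1}A_j^*[-j]\Big). \]
A morphism $A\to B$ is a map of differential graded algebras $C(B)\to C(A)$. The linear part of $Q$ is dual to the \emph{tangent complex}
$\T A=(\cdots\to A_2\xrightarrow{\partial}A_1\xrightarrow{\partial}A_0=TM)$.
We call $A$ a \emph{Lie $n$-algebroid} if $A_j=0$ for $j>n$. For $n=1$ this is a Lie algebroid, and over a point it is an $L_\infty$-algebra. Courant algebroids give examples with $n=2$ \cite{roy}, and singular foliations give examples of any length \cite{lls}.

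The global objects are Kan simplicial manifolds, or \emph{Lie $\infty$-groupoids}. Each such $X$ has a Lie $\infty$-algebroid $\Lie X$ \cite{sev2,lrwz,cdh}, and we say that $X$ \emph{integrates} $A$ if $\Lie X\cong A$.

For $n=1$ integration is well understood. Crainic and Fernandes \cite{cf} showed that a Lie algebroid comes from a Lie groupoid if and only if its monodromy is uniformly discrete. Tseng and Zhu \cite{tz} showed that it always comes from an \'etale stacky groupoid. Zhu \cite{zhu} identified this object with a truncated simplicial integration, proved that its source fibres are $2$-connected, and proved a Lie II theorem for morphisms from it to $2$-\'etale Lie $2$-groupoids. She also predicted that each further truncation level gains one degree of connectedness. Our first result constructs the top of this tower for every $A$.

\begin{thm}[Lie III]\label{thm:iii}
Every Lie $\infty$-algebroid $A$ over $M$ is integrated by a Lie $\infty$-groupoid $G(A)$ whose source fibres are weakly contractible. One has $G(A)_0=M$, and $G(A)_k$ is a Hausdorff, second countable manifold of dimension $\sum_{j=0}^k\binom kj\operatorname{rk}A_j$.
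\end{thm}

The groupoid $G(A)$ is weakly equivalent to the spatial realization of Sullivan and \v Severa \cite{sul,sev1},
\[ S_k(A)=\{\text{morphisms }T\Delta^k\to A\}, \]
formed with the class of differential forms of Section \ref{sec:forms}. This realization was studied for $L_\infty$-algebras by Getzler \cite{get} and Henriques \cite{hen}. \v Severa and \v Sira\v n \cite{ss} proved that for Lie $n$-algebroids it is a Kan simplicial Banach manifold, and cut out finite-dimensional \emph{local} groupoids over coordinate charts of $M$.

Two earlier results give global finite-dimensional models. Rogers and Wolfson \cite{rw} constructed one when $M$ is a point, using Postnikov towers. Such towers are not available over a general base, where the rank of $\partial$ jumps. Laurent-Gengoux and Louis \cite{ll} treated the algebroids which resolve a singular foliation, and state that their method applies more widely; but their degeneracy maps do not satisfy all the simplicial identities. The general problem is raised in \cite{cdh}.

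Now let $A$ be a Lie $n$-algebroid, $n\geq1$, and put $\fz_x=\ker(\partial:A_n\to A_{n-1})_x$. Each $a\in\fz_x$ gives a simplex $\underline a\in S_n(A)$. Its base map is constant at $x$, and its only other component is $a\cdot\vol$, where $\vol$ is the constant $n$-form of integral $1$. Define the \emph{monodromy}
\[ \cN_x=\{a\in\fz_x:\ \underline a\text{ is trivial in }\pi_n(S(A),x)\}. \]

\begin{thm}\label{thm:trunc}
Let $A$ be a Lie $n$-algebroid.
\begin{enumerate}
\item For every $k>n$, the truncation $\tau_kG(A)$ is a source-$k$-connected Lie $k$-groupoid integrating $A$.
\item $A$ is integrated by some Lie $n$-groupoid if and only if a neighborhood of the zero section of $A_n$ contains no non-zero element of $\bigcup_x\cN_x$. In that case the first statement holds for $k=n$ too.
\end{enumerate}
\end{thm}

For $n=1$ the second part is the criterion of \cite{cf}. Over a point, the corresponding condition for the truncation to be smooth is in \cite{hen,rw}. The criterion can fail for every $n$ (Example \ref{ep:periods}). It holds whenever $\partial:A_n\to A_{n-1}$ is injective on a dense set, for example for every transitive Courant algebroid.

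Finally we integrate morphisms. As in \cite{zhu}, the integral is defined on a hypercover of the domain. It suffices to use \emph{refinements} $Z\to H$, that is, \'etale hypercovers with $Z_0=H_0$. For these $\Lie Z=\Lie H$.

\begin{thm}[Lie II]\label{thm:ii}
Let $1\le k\le\infty$, let $H$ be a source-$k$-connected Lie $\infty$-groupoid, and let $X$ be a Lie $k$-groupoid. For every morphism $\phi:\Lie H\to\Lie X$ there are a refinement $Z\to H$ and a simplicial map $\Phi:Z\to X$ with $\Lie\Phi=\phi$. Any two such maps become simplicially homotopic, relative to $H_0$, on a common refinement.
\end{thm}

Thus $G(A)$ is universal among all Lie $\infty$-groupoids, and $\tau_kG(A)$ among Lie $k$-groupoids. For $n=1$ and $k=2$ we obtain the Lie II theorem of \cite{zhu}, without the \'etale hypothesis on the target. The connectedness assumption cannot be lowered (Example \ref{ep:tm}). The principle behind Theorem \ref{thm:ii} is known in derived geometry, through Nuiten's van Est theorem for higher stacks \cite{nui}. A cohomological version is in \cite{cdh}, and a Lie II theorem over a point is announced in \cite{rw}. Our version gives a strict map of finite-dimensional manifolds with exactly the prescribed derivative, and Theorem \ref{thm:iii} supplies a domain for it for every $A$.

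\section{Technical tools}

We use standard simplicial homotopy theory \cite{gj} freely. The one result we import from higher Lie theory is Theorem \ref{thm:cdh}.

\subsection{Higher groupoids, refinements and source fibres}

Manifolds are second countable and finite-dimensional unless they are called Banach. As usual for groupoids they need not be Hausdorff, but the manifolds of objects in our theorems are.

For Banach spaces, the words \emph{surjective, exact, quasi-isomorphism, Kan fibration} and \emph{weak equivalence} are meant in the split sense: the property holds after applying $\mathcal L(\mathbb E,-)$, for every Banach space $\mathbb E$. In a diagram chase one reads ``vector'' as ``bounded map from $\mathbb E$''. So a surjection has a bounded right inverse, an exact chain complex which is bounded below is contractible, and a map with surjective differential is a submersion. For Banach bundles over a Hausdorff manifold, right inverses and contractions can be chosen smoothly by a partition of unity.

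Let $X$ be a simplicial Banach manifold and write $X(K)=\hom(K,X)$. We call $X$ \emph{locally Kan} if the horn maps $X_m\to X(\Lambda[m,j])$ are submersions, and \emph{Kan} if they are also surjective. A Lie $\infty$-groupoid is a \emph{Lie $k$-groupoid} if they are diffeomorphisms for $m>k$. Then $X$ is $(k+1)$-coskeletal, so a simplicial map to $X$ or to $X^{\Delta[1]}$ need only be given in degrees $\le k+1$.

A pair $L\subset K$ of finite ordered simplicial complexes is \emph{collapsible} if $K$ collapses to $L$ and $L$ collapses to a point. Two nested cones with the same apex form such a pair, and barycentric subdivision preserves such pairs \cite{wh}. If $X$ is locally Kan, then $X(K)\to X(L)$ is a submersion of Banach manifolds, since each elementary collapse contributes a base change of a horn map.

The totally degenerate simplices $1_x$, $x\in X_0$, are the \emph{units}. The tangent spaces at them form a simplicial Banach space $T_xX$, whose Moore complex is $(\bigcap_{i\ge1}\ker d_i,\ d_0)$. A map is a \emph{tangent equivalence} if it is a weak equivalence on each $T_x$. It is a \emph{weak equivalence} if it is one on the simplicial sets of germs of maps from $(\R^d,0)$, for all $d\geq0$. The phrase \emph{on points} and the notation $\pi_m(X,x)$ refer to the underlying simplicial set. A \emph{homotopy} from $y$ to $y'$ in $X_k$ is a $z\in X_{k+1}$ with $d_0z=y'$ and $d_iz=d_is_0y$ for $i\ge1$.

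We call $Z\to Y$ \emph{submersive} if all its \emph{matching maps}
\[ Z_k\longrightarrow Z(\partial\Delta[k])\times_{Y(\partial\Delta[k])}Y_k \]
are submersions. The target is built from $Y_k$ by base changes of the lower matching maps, so by induction it is a Banach manifold. Submersive maps are tangent equivalences, and are stable under composition and base change. An increasing union of a sequence of submersive maps to $Y$ is called \emph{ind-submersive}; a map into the union is smooth if locally it is a smooth map into one stage. A \emph{refinement} of a Lie $\infty$-groupoid $H$ is a map $Z\to H$ with $Z_0=H_0$ whose matching maps are surjective and \'etale. It is \'etale in each degree and a trivial fibration on points.

The \emph{source fibre} of a Lie $\infty$-groupoid $X$ at $x$ is the simplicial manifold
\[ \bs^{-1}(x)_l=\{c\in X_{l+1}:\ d_{l+1}c=1_x\}, \]
with faces $d_0,\dots,d_l$. For a Lie groupoid or a stacky groupoid it presents the usual fibre. Its homotopy type is that of the diagonal of its levelwise singular complex. We call $X$ \emph{source-$k$-connected} if all these homotopy types are $k$-connected.

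\subsection{Kan replacement}

\begin{lemma}\label{lem:path}
Let $f:Y\to Y'$ be a tangent equivalence of locally Kan simplicial Banach manifolds. Form $P_f=Y\times_{Y'}Y'^{\Delta[1]}$ using either end of $\Delta[1]$. Then evaluation at the other end, $P_f\to Y'$, is submersive.
\end{lemma}

\begin{proof}
A prism collapses to each of its ends, so $P_f$ is a simplicial Banach manifold. The projections $TY\to Y$ and $TY'\to Y'$ are Kan fibrations. Pull them back along a $k$-simplex of $P_f$. We get fibrations $V\to\Delta[k]$ and $V'\to\Delta[k]\times\Delta[1]$, and a weak equivalence from $V$ to one end $V'_0$ of $V'$. Let $\Gamma\to\Delta[k]$ be the object of sections of $V'$ along $\Delta[1]$. Then $\Gamma\to V_0'\times_{\Delta[k]}V_1'$ is a fibration whose two components are trivial fibrations. Hence $V\times_{V'_0}\Gamma\to V_1'$ is a trivial fibration. By induction on $k$, its lifting property says that the $k$-th matching map of $P_f\to Y'$ has surjective differential.
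\end{proof}

\begin{lemma}\label{lem:kan}
Let $Y_1\leftarrow E\to Y_2$ be tangent equivalences, with $E$ locally Kan and $Y_1,Y_2$ Kan. There is a functorial factorization $E\to\hat E\to Y_1\times Y_2$ such that $E\to\hat E$ is a weak equivalence on points, and each $\hat E\to Y_i$ is ind-submersive and a Kan fibration on points.
\end{lemma}

\begin{proof}
Kan's functor $(\Ex Y)_k=Y(\sd\Delta[k])$ preserves locally Kan objects, does not change vertices and commutes with $T_x$. So $Y\to\Ex^\nu Y$ is a tangent equivalence. Let $R^\nu$ consist of the tuples $(e,y_1,y_2,\gamma_1,\gamma_2)$, where $e\in\Ex^\nu E$, $y_i\in Y_i$, and $\gamma_i\in(\Ex^\nu Y_i)^{\Delta[1]}$ runs from the image of $e$ to $y_i$. The map $R^\nu\to Y_1$ forgets first $(y_2,\gamma_2)$ and then $(e,\gamma_1)$. Both steps are base changes of maps as in Lemma \ref{lem:path}, so it is submersive. The same holds for $Y_2$.

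Put $\hat E=\bigcup_\nu R^\nu$ and $Y=Y_1\times Y_2$. On points, $\hat E$ is the base change of the mapping path fibration of $\Ex^\infty E\to\Ex^\infty Y$ along the weak equivalence $Y\to\Ex^\infty Y$. This gives the remaining claims.
\end{proof}

\subsection{Differentiation and infinitesimal nerves}

Let $C$ be a non-negatively graded commutative differential algebra. Adjoin variables $\vartheta_i$ of degree $-1$ with differential $1$, and put
\[ \cO_k(C)=Z^0\big(\Lambda(\vartheta_0,\dots,\vartheta_k)\otimes C\big). \]
This cosimplicial algebra is the Dold--Kan denormalization of $C$ with its shuffle product, written as in \cite{get2}. Setting one $\vartheta_i$ to zero identifies $\cO_k(C)$ with $\bigoplus_j\Lambda^j\R^k\otimes C^j$.

For $C=C(A)$ it is the algebra of functions on a \emph{thickened manifold} $\N_kA$, by which we mean a space that is locally a manifold times the spectrum of a Weil algebra. Maps from such a space to a Banach manifold are defined in charts by Taylor expansion. We call $\N A$ the \emph{infinitesimal nerve}. The Moore complex of $T_x\N A$ is $\T_xA$, up to signs that play no role.

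The top summand $\Lambda^k\R^k\otimes C^k(A)$ vanishes on degenerate simplices and is annihilated by all nilpotent functions. It contains $\Gamma(A_k^*)$, which gives a \emph{top coordinate} $c:\N_kA\to A_k$ lying over any chosen vertex map. The differential of $c$ identifies the Moore subspace of $T_x\N_kA$ with $(A_k)_x$.

\begin{thm}[Cabrera--del Hoyo \cite{cdh}]\label{thm:cdh}
A Hausdorff simplicial manifold $X$ has a Lie $\infty$-algebroid $\Lie X$ over $X_0$, whose tangent complex at $x$ is the Moore complex of $T_xX$. Maps of differential graded algebras $C(\Lie X)\to C$ correspond naturally to maps of cosimplicial algebras $C^\infty(X_\bullet)\to\cO_\bullet(C)$.
\end{thm}

This combines their Differentiation and Abstract Differentiation theorems; the adjunction goes back to \cite{sev2,pri}. It gives a natural map $\iota:\N\Lie X\to X$, which is an isomorphism on tangent spaces. The derivative $\phi$ of a simplicial map $\Phi$ is characterized by $\Phi\iota=\iota\,\N\phi$. The construction is local near the units, so by Lemma \ref{lem:haus} it extends to non-Hausdorff $X$.

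\subsection{Extending across degenerate simplices}

For a truncated simplicial manifold $U_0,\dots,U_k$ we write $D=\bigcup_is_i(U_{k-1})\subset U_k$.

\begin{lemma}\label{lem:haus}
If $U_{k-1}$ is Hausdorff, then $D$ has a Hausdorff neighborhood in $U_k$.
\end{lemma}

\begin{proof}
The boundary map $\beta:U_k\to U_{k-1}^{k+1}$ is injective on $D$, and each $\beta s_i$ is a closed embedding. So $\beta$ maps $D$ homeomorphically onto a closed set. Cover this set by a locally finite family of open sets $O_a$ such that $D\cap\beta^{-1}(\bar O_a)$ lies in a chart $C_a$. Consider the points $u\in\beta^{-1}(\bigcup O_a)$ which lie in $C_a$ whenever $\beta(u)\in\bar O_a$. They form an open neighborhood of $D$, and any two of them are separated by $\beta$ or lie in one chart.
\end{proof}

In the next two lemmas, $P\to U$ is a submersion from a Banach manifold, or an increasing union of a sequence of these, and $U$ is a Hausdorff manifold.

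\begin{lemma}\label{lem:patch}
Impose on a section $\mu$ of $P$ finitely many conditions $\mu\circ j_a=\ell_a$, where the $j_a$ are maps from thickened manifolds whose images have closed union $D\subset U$. If solutions exist near each point of $D$, then one exists near $D$.
\end{lemma}

\begin{proof}
Let $\mu$ and $\mu'$ be solutions near compact subsets $D'$ and $D''$ of $D$. They lie in one stage of $P$. After cutting $D''$ into finitely many pieces, we may assume that $\mu'(D'')$ lies in a convex fibre chart. Take a bump function $\chi$ which is $1$ near $D'$ and is supported in the domain of $\mu$. Since $\mu=\mu'$ on $D$, the section $\chi\mu+(1-\chi)\mu'$ is defined near $D''$, and it is a solution. It extends the germ of $\mu$ along $D'$ to $D'\cup D''$. Exhausting $D$, we get a section over $D$ of the sheaf of solutions. It extends to a neighborhood because $U$ is paracompact.
\end{proof}

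The next proof is Moore's filling algorithm. A related extension argument is used to construct frames in \cite{cdh}.

\begin{lemma}\label{lem:ext}
Let $U_0=M,U_1,\dots,U_k=U$ be a Hausdorff truncated simplicial manifold, except that $d_0:U_k\to U_{k-1}$ may be missing. Let $\iota:\N_jA\to U_j$ be the identity for $j=0$, commute with the structure maps, and be an isomorphism on tangent spaces. Suppose that $\ell:\N_kA\to P$ lifts $\iota$, that $\ell_i:U_{k-1}\to P$ lifts $s_i$, and that
\[ \ell_is_j=\ell_js_{i-1}\quad(j<i),\qquad \ell s_i=\ell_i\iota. \]
Then $P$ has a section $\mu$ near $D$ with $\mu s_i=\ell_i$ and $\mu\iota=\ell$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:patch} we may work near one point $z\in D$. A simplex in the images of $s_j$ and $s_i$, $j<i$, is in the image of $s_is_j$. So the $\ell_i$ prescribe a single value at $z$. In a fibre chart around this value, sections are Banach-valued functions. Choose one, $\mu$, with the right value at $z$. If $z$ is a unit we also arrange $\mu\iota=\ell$, which is possible because $\iota$ is a closed embedding.

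Now run in increasing order through the $i$ for which $z$ is in the image of $s_i$, and replace $\mu$ by
\[ \mu+(\ell_i-\mu s_i)\circ d_{i+1}. \]
This achieves $\mu s_i=\ell_i$. It keeps $\mu s_j=\ell_j$ for earlier $j$, because $d_{i+1}s_j=s_jd_i$ and $(\ell_i-\mu s_i)s_j=(\ell_j-\mu s_j)s_{i-1}=0$. It keeps $\mu\iota=\ell$, because $(\ell_i-\mu s_i)\iota=(\ell-\mu\iota)s_i=0$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $H$ be a Lie $\infty$-groupoid, let $R\to H$ be ind-submersive, and let $\ell:\N\Lie H\to R$ lift $\iota$. Suppose that the matching maps of $R\to H$ are onto in degrees $\le m$, where $m\le\infty$. Then there are a refinement $Z\to H$ and a lift $Z\to R$, defined in degrees $\le m$, which extends $\ell$.
\end{lemma}

\begin{proof}
Put $Z_0=H_0$ and lift it by $\ell$. Suppose that Hausdorff manifolds $Z_j$ and their lifts are constructed for $j<k\le m$. The manifold $U=Z(\partial\Delta[k])\times_{H(\partial\Delta[k])}H_k$ is \'etale over $H_k$, and it receives the degeneracies and $\iota$. Let $P\to U$ be the base change of the $k$-th matching map of $R$. The degeneracies of $R$ provide lifts $\ell_i$.

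By Lemmas \ref{lem:haus} and \ref{lem:ext}, $P$ has a section compatible with the $\ell_i$ and $\ell$ on a Hausdorff neighborhood $O_0$ of $D$. Cover $U$ by charts $O_1,O_2,\dots$ over which $P$ has sections. Put $Z_k=\bigsqcup_{a\ge0}O_a$, with the degeneracies landing in $O_0$. In degrees above $m$, put $Z_k=U$.
\end{proof}

\subsection{Forms on polyhedra}\label{sec:forms}

We need a class of forms that is stable under subdivision. A \emph{polyhedron} is a finite union of simplices with rational vertices in some $\R^d$. All triangulations and piecewise linear (PL) maps are rational. Consider the compatible families of real polynomial forms on the simplices of some triangulation of $K$, up to subdivision. Let $\Omega(K)$ be their completion in the norm $\sup|\omega|+\sup|d\omega|$. It is a separable Banach differential algebra, functorial for PL maps, with the following properties.
\begin{enumerate}
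\item Restriction to a subpolyhedron $L$ is surjective: pull back along a PL retraction of a neighborhood of $L$ and multiply by a PL cut-off function. We write $\Omega(K,L)$ for the kernel. It follows that $\Omega(K\cup K')=\Omega(K)\times_{\Omega(K\cap K')}\Omega(K')$.
\item Fibre integration along a PL homotopy is a bounded chain homotopy. With (1), induction over simplices shows that integration maps $\Omega(K,L)$ quasi-isomorphically to the simplicial cochains of $(K,L)$.
\item $\Omega^0(K)$ is a closed algebra of Lipschitz functions. By polynomial approximation and Taylor's formula, smooth functions act smoothly on it and on its closed unital subalgebras.
\end{enumerate}

Give the category of polyhedra the topology of finite covers by subpolyhedra. For a simplicial presheaf $F$ on it, let $\|F\|$ be the diagonal of $F(\Delta^\bullet)$. The following is a version of a theorem of Dugger and Isaksen \cite{di}.

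\begin{lemma}\label{lem:shape}
The functor $\|\cdot\|$ takes local weak equivalences to weak equivalences.
\end{lemma}

\begin{proof}
It preserves homotopy colimits, and takes a polyhedron $K$ to its PL singular complex, which has the homotopy type of $K$. So for any space $Y$ we have $\mathrm{Map}(\|F\|,Y)\simeq\mathrm{Map}(F,\underline Y)$, where $\underline Y(K)=\mathrm{Map}(K,Y)$. The presheaf $\underline Y$ satisfies descent for finite covers by subcomplexes. If $Y$ is truncated, then so is $\underline Y$, and therefore $\mathrm{Map}(-,\underline Y)$ inverts local weak equivalences \cite[6.5.2.9, 6.5.2.14]{lurie}. Maps to truncated spaces detect weak equivalences.
\end{proof}

We will use that local trivial fibrations are local weak equivalences, and that the latter are stable under base change along local fibrations \cite[Chap.~4]{jar}.

\section{The universal groupoid of a Lie $\infty$-algebroid}

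\subsection{The Banach version}

Let $\MC(K,A)$ be the set of \emph{Maurer--Cartan forms}, that is, of differential algebra maps $C(A)\to\Omega(K)$. Its topology and its smooth families are defined by evaluation on the elements of $C(A)$. Finitely many elements suffice, so it is metrizable and second countable. Put $S_k(A)=\MC(\Delta^k,A)$. Then $S(A)(K)=\MC(K,A)$ for every ordered complex $K$, and the units are the constant maps. Since pull-back to a small simplex makes forms of positive degree small, for each $\alpha\in\MC(K,A)$ we have:
\begin{equation}\label{eq:small}
\text{the simplices of $\alpha|_{\sd^\nu K}$ tend uniformly to a compact set of units as $\nu\to\infty$.}
\end{equation}
In Section \ref{sec:ii} we meet auxiliary algebroids with non-Hausdorff base. For these, Maurer--Cartan forms are defined by gluing over triangulations whose simplices map into charts, and the local arguments below are unchanged.

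We follow the Kuranishi method of \cite{ss}. Choose coordinates centred at $x\in M$ and put $W=\T_xA$. A Maurer--Cartan form near $1_x$ is a small element $\alpha\in(\Omega(K)\otimes W)^0=\bigoplus_j\Omega^j(K)\otimes W_j$ with
\[ F(\alpha):=d\alpha-Q(\alpha)=0. \]
The derivative of $F$ at $0$ is the total differential $\delta$ of $\Omega(K)\otimes W$. The identity $Q^2=0$ gives the Bianchi identity $\delta_\alpha F(\alpha)=0$, where $\delta_\alpha v=dv+\sum_iv^i(\partial_iQ)(\alpha)$ is continuous in $\alpha$ and $\delta_0=\delta$.

\begin{lemma}\label{lem:kur}
Let $L\subset K$, and let $\mathfrak b\subset\Omega(K)$ and $\mathfrak a\subset\Omega(L)$ be closed unital differential subalgebras. Suppose that restriction is a surjection $\mathfrak b\to\mathfrak a$ with acyclic kernel $J$. Then a local diffeomorphism of $(\mathfrak b\otimes W)^0$, fixing $0$ and lying over $(\mathfrak a\otimes W)^0$, carries the solutions with coefficients in $\mathfrak b$ onto
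\[ \{\text{solutions with coefficients in }\mathfrak a\}\times Z^0(J\otimes W). \]
\end{lemma}

\begin{proof}
Choose a graded splitting $\mathfrak b=\mathfrak a\oplus J$. Write $\alpha=\beta+\gamma$ accordingly, and let $F_J$ be the $J$-component of $F$. Let $h$ be a contraction of $J\otimes W$ with $h^2=0$. The map
\[ (\beta,\gamma)\mapsto\big(\beta,\ \delta h\gamma+hF_J(\alpha)\big) \]
has invertible derivative at $0$. If $F(\alpha)=0$, then $\beta$ is a solution and the second component is closed. Conversely, these two conditions give $F=F_J$ and $hF=0$. Then $F=h\delta F=h(\delta-\delta_\alpha)F$, which forces $F=0$ for small $\alpha$.
\end{proof}

The same proof works with coefficients in a Weil algebra. Call a morphism of Lie $\infty$-algebroids a \emph{submersion} if it is surjective on all tangent complexes.

\begin{prop}\label{prop:banach}
$S(A)$ is a Kan simplicial Banach manifold, and $T_xS(A)=\Sigma(\T_xA)$, where $\Sigma_k(W)=Z^0(\Omega(\Delta^k)\otimes W)$. If $B'\to B$ is a submersion, then so is
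\begin{equation}\label{eq:rel}
\MC(K,B')\longrightarrow\MC(K,B)\times_{\MC(L,B)}\MC(L,B')
\end{equation}
whenever $(K,L)$ is a collapsible pair, or $K$ is collapsible and $L=\emptyset$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:kur} to restriction to a vertex, and then to restriction to $L$. Near the units, $\MC(K,A)$ is a submanifold of $(\Omega(K)\otimes W)^0$ with tangent space $Z^0(\Omega(K)\otimes W)$ at $1_x$, and it submerses to $\MC(L,A)$. At a unit, the differential of \eqref{eq:rel} is obtained by applying $Z^0$ to a surjection of complexes with acyclic kernel $\Omega(K,L)\otimes\ker(\T B'\to\T B)$. So it is surjective.

Near an arbitrary form, subdivide $K$ until all simplices lie in the neighborhoods of the units where these facts hold for horns. This is possible by \eqref{eq:small}. The subdivided pair is collapsible, and each elementary collapse contributes a base change of a submersion. Hence the spaces are manifolds and \eqref{eq:rel} is a submersion everywhere. The case $L=\emptyset$ follows from the case of a vertex. Finally, horns are filled by pulling back along a PL retraction of the simplex onto the horn.
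\end{proof}

The Moore cycles of $\Sigma(W)$ in degree $k$ are $Z^0(\Omega(\Delta^k,\partial\Delta^k)\otimes W)$. The Moore boundaries are the coboundaries there, because the forms on $\Delta^{k+1}$ vanishing on a horn are acyclic. So
\begin{equation}\label{eq:pi}
H_k(W)\cong\pi_k\Sigma(W),\qquad a\mapsto a\cdot\vol.
\end{equation}

Let $t_i$ be the barycentric coordinates on $\Delta^k$, let $\Theta=\sum t_i\vartheta_i$, and let $d\Theta=\sum dt_i\,\vartheta_i$. For $\xi\in C^j(A)$ put
\begin{equation}\label{eq:eta}
\eta^*(\xi)=(-d\Theta)^j\,(\xi-\Theta\,Q\xi)\ \in\ \Omega^j(\Delta^k)\otimes\cO_k(C(A)).
\end{equation}
This is multiplicative, satisfies $d\eta^*=\eta^*Q$, and is natural in $[k]$ and $A$. So it defines a simplicial map $\eta:\N A\to S(A)$. Its coefficients are Whitney's elementary forms. We fix the sign of the top coordinate by $c^*\xi=\int_{\Delta^k}\eta^*\xi$. The induced map $\eta_*$ of Moore complexes then sends a cycle $a$ to $a\cdot\vol$, so it is a quasi-isomorphism by \eqref{eq:pi}.

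\subsection{The finite-dimensional version}

For a Lie algebroid, homotopy of paths is a regular foliation, and one obtains a finite-dimensional model by taking transversals \cite{cf,tz}. In general the codimension of the homotopy classes jumps. We will still take transversals, one degree at a time, but they may meet the classes in positive dimension. The difficulty is to make them contain all degenerate simplices while keeping the right dimension.

Let $Y$ be a locally Kan simplicial Banach manifold. Put $V_m=\bigcap_{i\ge1}\ker Td_i\subset TY_m$ and $\partial=Td_0$. For $y\in Y_k$, $k\ge1$, define
\[ \V(y)=\big(\cdots\to V_{k+2}(s_0^2y)\to V_{k+1}(s_0y)\to V_k(y)\big),\qquad \cB_y=\partial V_{k+1}(s_0y). \]
Thus $\V$ is a complex of Banach bundles over $Y_k$. All faces of a vector in $\cB_y$ vanish.

\begin{lemma}\label{lem:transport}
\begin{enumerate}
\item If $z\in Y_{k+1}$ and $d_jz=y$, then $Td_j$ maps $\bigcap_{i\ne j}\ker T_zd_i$ onto $\cB_y$.
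\item Over $Y_k$ there are a complex of Banach bundles $\mathbb G$ and surjective quasi-isomorphisms $\V\leftarrow\mathbb G\to(s_0d_0)^*\V$. Over the units they have a common section.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v\in T_yY_k$ have vanishing faces. Consider the section of the fibration $z^*TY\to\Delta[k+1]$ over $\partial\Delta[k+1]$ which is $v$ on the $j$-th face and zero elsewhere. The base is contractible, so the section extends if and only if it is null-homotopic. Since $y^*TY\subset z^*TY$ is a weak equivalence, this means that the sphere formed by $v$ and $0$ is null-homotopic in $y^*TY$. That condition does not involve $z$ or $j$.

(2) Let $Y_{/d_0y}$ be the simplicial set whose $l$-simplices are the $z\in Y_{l+k}$ whose last $k$ vertices span $d_0y$. Let $\mathcal V_l$ consist of the tangent vectors at such $z$ that are killed by $d_{l+1},\dots,d_{l+k}$. Then $\mathcal V\to Y_{/d_0y}$ is a Kan fibration, because a horn in $\mathcal V$ together with these zero faces is a horn in $TY$. The Moore complex of the fibre over a vertex $y'$ is $\V(y')$, shifted by $k$.

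The edge $s_1y$ joins the vertices $y$ and $s_0d_0y$. The simplicial Banach space of sections of $\mathcal V$ over this edge maps to both fibres by trivial fibrations. Let $\mathbb G(y)$ be its Moore complex, shifted back. It is built by fibre products and kernels of surjective bundle maps, so it is a complex of bundles over $Y_k$. If $y$ is a unit the edge is degenerate, and the constant sections give the common section.
\end{proof}

\begin{thm}\label{thm:model}
There are a Hausdorff Lie $\infty$-groupoid $G=G(A)$, with the dimensions stated in Theorem \ref{thm:iii}, an isomorphism $\Lie G\cong A$, and a weak equivalence $\theta:G\to S(A)$ with $\theta\iota=\eta$.
\end{thm}

\begin{proof}
Write $v$ for the last vertex of a simplex. We construct a tower $\cdots\to Y^1\to Y^0=S(A)$ of Hausdorff, second countable Kan simplicial Banach manifolds, with compatible maps $\eta:\N A\to Y^k$, such that:
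\begin{itemize}
\item[(i)] $Y^k\to Y^{k-1}$ is a weak equivalence, and an isomorphism in degrees $<k$;
\item[(ii)] $G_k:=Y^k_k$ is a manifold of pure finite dimension, and $\eta:\N_kA\to G_k$ is an isomorphism on tangent spaces;
\item[(iii)] over $G_k$ there is a quasi-isomorphism $\psi:v^*A_{\ge k+1}\to s_0^*\V$, equal to $\eta_*$ over $M$.
\end{itemize}
For $k=0$ take $\psi=\eta_*$. Now let $k\ge1$, and suppose that $Y=Y^{k-1}$ and its $\psi$ are given.

\medskip\noindent\emph{Step 1: framings.}
Let $y:T\to Y_k$ be a map from a Hausdorff manifold. Lift $(d_0y)^*\psi$ to a chain map into $y^*\mathbb G$ and project it to $y^*\V$. We call the resulting quasi-isomorphism
\[ \varphi:(vy)^*A_{\ge k}\to y^*\V \]
a \emph{framing} of $y$. The kernel of $\mathbb G\to(s_0d_0)^*\V$ is contractible. So framings exist, and they extend from closed submanifolds of $T$. By the last claim of Lemma \ref{lem:transport}, $\eta_*$ is a framing of the units.

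\medskip\noindent\emph{Step 2: slices.}
The manifold $\Lambda=Y(\Lambda[k,0])$ has pure finite dimension. Let $\mu$ be a section of $Y_k\to\Lambda$ over an open set $O$, with a framing $\varphi$. Let $U$ be a neighborhood of the zero section $O$ in $(v\mu)^*A_k$. Suppose that $\theta:U\to Y_k$ is a map over $\Lambda$ such that
\begin{equation}\label{eq:jet}
\text{along $O$, the value of $\theta$ is $\mu$ and its vertical derivative is $\varphi_k$.}
\end{equation}
Put $F=\ker(TU\to T\Lambda)$. Since $\varphi$ is a quasi-isomorphism, the map
\begin{equation}\label{eq:onto}
(T\theta,\partial):F\oplus V_{k+1}\longrightarrow V_k
\end{equation}
is surjective along $O$. Shrink $U$ so that it is surjective everywhere. As $U\to\Lambda$ is a submersion, this gives
\begin{equation}\label{eq:transv}
T\theta(TU)+\cB=TY_k.
\end{equation}
Extend $\varphi$ to a framing of $\theta$. Using \eqref{eq:onto}, write
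\begin{equation}\label{eq:bh}
\varphi_k=T\theta\circ b+\partial h,\qquad b:(v\theta)^*A_k\to F,\quad h:(v\theta)^*A_k\to V_{k+1},
\end{equation}
with $(b,h)=(\id,0)$ along $O$. Shrink $U$ again so that $b$ is invertible. We call the result a \emph{slice}. Every point of $Y_k$ lies on a slice: take a local section $\mu$ through it, and put $\theta(\lambda,a)=\mu(\lambda)+\varphi_k(\lambda)a$ in a fibre chart.

\medskip\noindent\emph{Step 3: a slice containing all degenerate simplices.}
Let $w:\Lambda\to M$ be the last vertex that belongs to the horn, and put $U_k=w^*A_k$. It has faces $d_1,\dots,d_k$ to $G_{k-1}$. The zero section gives it degeneracies from $G_{k-1}$. The horn of $\eta$ and the top coordinate $c$ give a compatible map $\iota:\N_kA\to U_k$, which is an isomorphism on tangent spaces by (ii).

Apply Lemma \ref{lem:ext} to $P=U_k\times_\Lambda Y_k$. We get a map $\theta^0$ from a neighborhood of $D$ to $Y_k$, over $\Lambda$, with $\theta^0s_i=s_i$ and $\theta^0\iota=\eta$. Let $\mu:O\to Y_k$ be its restriction to the zero section. Then $v\mu=w$; for $k=1$ this holds because $\mu=s_0$. Choose a framing $\varphi$ of $\mu$ which equals $\eta_*$ over $M$. In a fibre chart put
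\[ \theta(\lambda,a)=\theta^0(\lambda,a)+\big(\varphi_k(\lambda)-\partial_a\theta^0(\lambda,0)\big)a. \]
This satisfies \eqref{eq:jet}. The coefficient of $a$ vanishes on $M$, so its pull-back by $\iota$ is nilpotent and annihilates the top coordinate. Hence $\theta\iota=\eta$. By Lemma \ref{lem:patch} there is a single $\theta$ near $O$ with these two properties. It defines a slice, which contains $D$ and satisfies $\theta s_i=s_i$.

\medskip\noindent\emph{Step 4: the next stage of the tower.}
The homotopies in $Y_{k+1}$ form a Banach manifold that submerses onto $Y_k$ by $d_1$, as a base change of a horn map. For a slice $U$, put
\[ \cH_U=\{(z,g):\ g\in U,\ z\text{ is a homotopy with }d_0z=\theta(g)\}. \]
By Lemma \ref{lem:transport}(1) and \eqref{eq:transv}, this is a Banach manifold and $d_1:\cH_U\to Y_k$ is a submersion. The open images of these maps cover $Y_k$, and countably many suffice. Let $G_k$ be the disjoint union of such a countable family of slices and the slice of Step 3. With the faces $d_i\theta$ and the degeneracies of Step 3, $G_0,\dots,G_k$ is a truncated simplicial manifold. Put
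\[ Y'=Y^k=\cosk_kG\times_{\cosk_kY}Y. \]
An $m$-simplex of $Y'$ is an $m$-simplex of $Y$ with a lift to $G_k$ of each $k$-dimensional face. The maps $\iota$ and $\eta$ give $\eta:\N A\to Y'$, and (ii) holds.

We check that the horn maps of $Y'$ are surjective submersions. In degree $k$ they are submersions by \eqref{eq:transv}. They are onto because every $k$-simplex of $Y$ is homotopic to one coming from $G_k$. In degree $k+1$ we have
\[ Y'_{k+1}=\big(Y'(\Lambda[k+1,j])\times_{Y(\Lambda[k+1,j])}Y_{k+1}\big)\times_{d_j,\,Y_k,\,\theta}G_k. \]
By Lemma \ref{lem:transport}(1) and \eqref{eq:transv}, this is a Banach manifold that submerses to $Y'(\Lambda[k+1,j])$. The map is onto, since the missing face of a filler may be changed by any homotopy. In higher degrees a horn contains all $k$-faces, so the horn maps are base changes of those of $Y$.

On germs, $Y'\to Y$ is a map of Kan complexes. Its matching maps are bijective in degrees other than $k$. In degree $k$ they are surjective up to homotopy, because $\cH_{G_k}\to Y_k$ is a surjective submersion. This proves (i).

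\medskip\noindent\emph{Step 5: the next $\psi$.}
Let $\V'$ be the complex of $Y'$ over $G_k$. It has
\[ \V'_k=F,\qquad \V'_{k+1}=F\times_{V_k}V_{k+1},\qquad \V'_m=V_m\quad(m\ge k+2). \]
The projection $\V'\to\theta^*\V$ is a quasi-isomorphism, because \eqref{eq:onto} is surjective. Define
\[ \psi'_k=b,\qquad \psi'_{k+1}=(b\partial,\ \varphi_{k+1}-h\partial),\qquad \psi'_m=\varphi_m\quad(m\ge k+2). \]
By \eqref{eq:bh} this is a chain map $v^*A_{\ge k}\to\V'$, and its projection is homotopic to $\varphi$. So $\psi'$ is a quasi-isomorphism. It is invertible in degree $k$, hence it remains a quasi-isomorphism when that degree is removed. Over $M$ it equals $\eta_*$. This proves (iii).

\medskip
The tower is eventually constant in each degree. Its limit $G$ is Kan, and $\theta:G\to S(A)$ is a weak equivalence by (i). By Theorem \ref{thm:cdh}, the map $\N A\to G$ corresponds to a morphism $A\to\Lie G$ over $\id_M$. By (ii) this is an isomorphism on tangent complexes, hence an isomorphism. The dimension formula also follows from (ii).
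\end{proof}

\section{Lie II theorem}\label{sec:ii}

Let $X$ be a Lie $\infty$-groupoid and $B=\Lie X$. We compare $X$ with $S(B)$ through the d\'ecalage of $X$, as in proofs of van Est theorems (compare \cite{cdh}). For a Lie group, the comparison passes from a flat connection $\alpha$ to the solutions of $g^{-1}dg=\alpha$.

\subsection{The holonomy correspondence}

For a subcomplex $L\subset\Delta[l]$, let $B^L$ be the Lie $\infty$-algebroid of the simplicial manifold $m\mapsto X(L\star\Delta[m])$, where $\star$ is the join. Thus $B^\emptyset=B$, and $B^l:=B^{\Delta[l]}$ has base $X_{l+1}$. We record three facts.
\begin{itemize}
\item For $L\subset L'$ the morphism $B^{L'}\to B^L$ is a submersion, since $L\star\Delta[m]\subset L'\star\Delta[m]$ is a pair of cones.
\item $B^{L\cup L'}=B^L\times_{B^{L\cap L'}}B^{L'}$, since the comparison is an isomorphism on bases and on tangent complexes.
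\item Regard $X_l$ as an algebroid with all bundles zero. Then $B^l\to X_l$ is a quasi-isomorphism on tangent complexes. Indeed $X_{l+1+\bullet}\to X_l$ is submersive, because $\Delta[l]\star\partial\Delta[m]\subset\Delta[l]\star\Delta[m]$ is a pair of cones.
\end{itemize}
Put $E(X)_k=S_k(B^k)$. The morphisms $B\leftarrow B^k\to X_k$ give natural maps of simplicial Banach manifolds
\[ S(B)\xleftarrow{\ \pp\ }E(X)\xrightarrow{\ \qq\ }X. \]

\begin{prop}\label{prop:E}
\begin{enumerate}
\item $\pp$ is submersive. In particular $E(X)$ is locally Kan.
\item $\qq$ is a tangent equivalence.
\item $\pp$ is a weak equivalence on points.
\item There is a natural map $\kappa:\N B\to E(X)$ with $\pp\kappa=\eta$ and $\qq\kappa=\iota$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) A point of the $k$-th matching object is a form $\alpha\in\MC(\Delta^k,B)$ with compatible lifts $w_\sigma\in\MC(\sigma,B^\sigma)$ over the proper faces $\sigma$. For a face $\rho$, let $\St\rho$ be the union of the proper faces containing $\rho$. It is a cone, or it is empty if $\rho=\Delta^k$. The $w_\sigma$ with $\sigma\supset\rho$ define an element of $\MC(\St\rho,B^\rho)$.

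To give a preimage in $E(X)_k$, go through the faces $\rho$ in order of increasing dimension. At each step, extend this element to $\Delta^k$ over the element of $\MC(\Delta^k,B^{\partial\rho})$ already chosen. This factors the matching map into base changes of the submersions \eqref{eq:rel}.

(2) At a vertex $c\in X_1$, the space $T_cE(X)$ is the diagonal of $(l,m)\mapsto\Sigma_m(\T_{s_0^lc}B^l)$. For each $l$, this maps by a weak equivalence to the tangent space of $X_l$, by the third fact above and \eqref{eq:pi}.

(3) On points, $\pp$ is obtained by applying $\|\cdot\|$ to $\MC(-,B^\bullet)\to\MC(-,B)$. By Lemma \ref{lem:shape} it suffices to show that this is a local trivial fibration. So we must lift a form in $\MC(K,B^{\partial\Delta[l]})$ to $B^l$ on each simplex of some subdivision. The map of bases $X_{l+1}\to X(\Lambda[l+1,l+1])$ is onto. Hence, by Proposition \ref{prop:banach}, the image of $S_m(B^l)\to S_m(B^{\partial\Delta[l]})$ is an open set containing all units. Now use \eqref{eq:small}.

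(4) Let $\Omega$ denote the polynomial forms on $\Delta^k$, let $C=C(B)$, and write $\vartheta'_i$ for the variables of $\cO_m(\Omega)$. The elements $u_{ij}=t_j-\vartheta_i'dt_j$ lie in $\cO_m(\Omega)$, and $\sum_ju_{ij}=1$. Consider the substitution which fixes $\vartheta_0,\dots,\vartheta_k$ and sends
\[ \vartheta_{k+1+i}\ \longmapsto\ \sum\nolimits_ju_{ij}\vartheta_j=\Theta-\vartheta_i'\,d\Theta. \]
It defines algebra maps $\cO_{k+1+m}(C)\to\cO_m(\Omega\otimes\cO_k(C))$, cosimplicial in $m$ and natural in $[k]$. Precompose them with $\iota^*$. By Theorem \ref{thm:cdh} we get $C(B^k)\to\Omega\otimes\cO_k(C)$, that is, a map $\kappa:\N_kB\to E(X)_k$.

The first $k+1$ variables are fixed, so $\qq\kappa=\iota$. Let $\omega=\sum_I\vartheta'_I\xi_I\in\cO_m(C)$, where $|I|=\deg\xi_I$. Taylor's formula in $\Theta$ and the cocycle condition $\sum_i\partial\omega/\partial\vartheta'_i=-Q\omega$ give
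\[ \omega(\Theta-\vartheta'd\Theta)=\sum\nolimits_I\vartheta_I'\,(-d\Theta)^{|I|}(\xi_I-\Theta\,Q\xi_I). \]
By \eqref{eq:eta} this says $\pp\kappa=\eta$.
\end{proof}

Let $\hat E(X)$ be the replacement of Lemma \ref{lem:kan}; we keep the names $\pp,\qq,\kappa$. Then $\pp:\hat E(X)\to S(B)$ is a trivial fibration on points. We get maps, natural in $X$,
\[ \hol_X=\qq_*\pp_*^{-1}:\ \pi_m(S(B),x)\to\pi_m(X,x). \]

\begin{prop}\label{prop:fibre}
On points, the homotopy fibre of $\qq$ over $x$ is weakly equivalent to $\bs^{-1}(x)$.
\end{prop}

\begin{proof}
Let $\mathcal F^l$ be the Lie algebroid of the foliation of $X_{l+1}$ by the fibres of $d_{l+1}$. By the third fact above, the anchor $B^l\to\mathcal F^l$ is surjective on tangent complexes, with an acyclic kernel $W$ in positive degrees. Near a given point, choose homogeneous functions $\xi^a$ on $B^l$ whose linear parts form a basis of a complement to the cocycles in $W^*$. In any bounded range of degrees, the $\xi^a$, the $Q\xi^a$ and the coordinates of $\mathcal F^l$ are local coordinates on $B^l$.

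So locally a lift of a Maurer--Cartan form from $\mathcal F^l$ to $B^l$ is a free choice of one form for each $\xi^a$, and such choices extend from subpolyhedra. Extending simplex by simplex over a fine subdivision, we see that $S(B^l)\to S(\mathcal F^l)$ is a trivial fibration on points. Hence $E(X)\to\|P\|$ is a weak equivalence over $X$, where
\[ P_l(K)=\{(y,f):\ y\in X_l,\ f:K\to d_{l+1}^{-1}(y)\text{ of class }\Omega^0\}. \]

Regard the simplicial set $X$ as a constant presheaf. Then $P\to X$ is a local fibration, because $X_{l+1}\to X(\Lambda[l+1,j])$ is a surjective submersion for $j\le l$. For a simplex $\sigma:\Delta[m]\to X$ put $P^\sigma=\Delta[m]\times_XP$. Every map of simplices induces a local weak equivalence between these presheaves. By Lemma \ref{lem:shape} it induces a weak equivalence between the simplicial sets $\|P^\sigma\|=\Delta[m]\times_X\|P\|$. By Quillen's Theorem B \cite[IV.5]{gj}, the fibre $\|P^x\|$ is therefore the homotopy fibre. It is the diagonal singular complex of $\bs^{-1}(x)$, formed with simplices of class $\Omega^0$. Approximation in charts shows that this class gives the usual homotopy type.
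\end{proof}

\subsection{Integrating morphisms}

\begin{proof}[Proof of Theorem \ref{thm:ii}]
Let $A=\Lie H$ and $B=\Lie X$. Using $S(\phi)\pp:\hat E(H)\to S(B)$, form
\[ R=\hat E(H)\times_{S(B)}\hat E(X)\longrightarrow\hat E(H)\xrightarrow{\ \qq\ }H. \]
The composite is ind-submersive. On points, the first map is a trivial fibration, and by Proposition \ref{prop:fibre} the second is a Kan fibration with $k$-connected fibres. So the matching maps of $R\to H$ are onto in degrees $\le k+1$. The map $(\kappa,\ \kappa\,\N\phi):\N A\to R$ lifts $\iota$.

Lemma \ref{lem:lift} gives a refinement $Z$ and an extension $Z\to R$ in degrees $\le k+1$. Compose it with $\qq:\hat E(X)\to X$. Since $X$ is $(k+1)$-coskeletal, we get a simplicial map $\Phi:Z\to X$ with $\Phi\iota=\iota\,\N\phi$. Thus $\Lie\Phi=\phi$.

For uniqueness, pass to the fibre product of the two refinements. So let $\Phi_0,\Phi_1:Z\to X$ both have derivative $\phi$. On points, $Z\to H$ and $\hat E(Z)\to\hat E(H)$ are weak equivalences, so $\hat E(Z)\to Z$ again has $k$-connected fibres. Both maps $\hat E(\Phi_i):\hat E(Z)\to\hat E(X)$ cover $S(\phi)$. Let $R'$ consist of the pairs $(e,\gamma)$, where $e\in\hat E(Z)$, and $\gamma\in\hat E(X)^{\Delta[1]}$ runs from $\hat E(\Phi_0)e$ to $\hat E(\Phi_1)e$ and projects to a constant path in $S(B)$.

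The matching maps of $R'\to\hat E(Z)$ describe lifts along $\pp$ over a prism, relative to its boundary. So $R'\to\hat E(Z)$ is a trivial fibration on points, and $R'\to Z$ is ind-submersive. By naturality $\hat E(\Phi_0)\kappa=\kappa\,\N\phi=\hat E(\Phi_1)\kappa$, so $\kappa$ and the constant path define $\N A\to R'$. Apply Lemma \ref{lem:lift} to $R'\to Z$. On the resulting refinement, $\qq\gamma$ is a homotopy from $\Phi_0$ to $\Phi_1$. It is constant on $\N A$, and in particular on $H_0$.
\end{proof}

\begin{remark}
Suppose that $H$ is itself a Lie $k$-groupoid, $k<\infty$. Two $k$-simplices of $Z$ with the same boundary and the same image in $H$ are homotopic, so they have the same image in $X$. Hence $\Phi$ descends to the Lie $k$-groupoid $\cosk_{k-1}Z\times_{\cosk_{k-1}H}H$. For $k=2$ this is a special generalized morphism in the sense of \cite{zhu}.
\end{remark}

\section{Connectedness}

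A connected Lie group is generated by any neighborhood of its unit. The following analogue lets us deduce the connectedness of $G(A)$ from the naturality of $\hol$.

\begin{lemma}\label{lem:gen}
For $G=G(A)$, the maps $\hol_G:\pi_m(S(A),x)\to\pi_m(G,x)$ are surjective.
\end{lemma}

\begin{proof}
Since $\theta$ is a weak equivalence, it suffices to show that $f=\theta\qq:E(G)\to S(A)$ is surjective on homotopy groups. As $\theta\iota=\eta$, the map $f$ is a tangent equivalence. By Lemma \ref{lem:path} we may replace it by the submersive map $P_f\to S(A)$. The map $\kappa$ gives a section of this map over $M$, and in this proof \emph{unit} means a unit at a point of that section.

Represent a homotopy class by $\alpha\in\MC(K,A)$, with $K=\partial\Delta^{m+1}$. It defines a map $\|K\|\to S(A)$, and each $\sd^\nu K\to\|K\|$ is a weak equivalence. So it is enough to lift $\sd^\nu K\to S(A)$ to $P_f$ for one $\nu$, using the section on vertices.

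We claim that for each $j$ and all large $\nu$ there are lifts on the $j$-skeleton whose simplices tend uniformly to a compact set of units as $\nu\to\infty$. This holds for $j=0$. If it holds for $j-1$, then by \eqref{eq:small} the lifting problems for the $j$-simplices tend uniformly to the images of these units in the matching object. The matching map is open. So, given any neighborhood of the units, for large $\nu$ all these problems can be solved in it. This proves the claim, and the case $j=m$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iii}]
By Theorem \ref{thm:model} and Proposition \ref{prop:fibre}, it remains to show that $\hol_G$ is bijective. Apply Lemma \ref{lem:lift} to $G\times_{S(A)}\hat E(G)\to G$ and the lift $(\iota,\kappa)$. We get a refinement $\pi:Z\to G$ and a map $e:Z\to\hat E(G)$ with $\pp e=\theta\pi$ and $e\iota=\kappa$. Put $\Phi=\qq e$. Then
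\[ \Phi_*=\hol_G\,\theta_*\,\pi_*,\qquad \Lie\Phi=\id=\Lie\pi. \]
By naturality, $\Phi_*\hol_Z=\hol_G=\pi_*\hol_Z$. Since $\pi_*$ is bijective, Lemma \ref{lem:gen} shows that $\hol_Z$ is onto. Hence $\Phi_*=\pi_*$, and so $\hol_G\,\theta_*=\id$. As $\theta_*$ is bijective, so is $\hol_G$.
\end{proof}

\section{Truncations and monodromy}

In this section $A$ is a Lie $n$-algebroid, $G=G(A)$ and $k\ge n$. The truncation $\tau_kG$ identifies two simplices if they have the same $(k-1)$-skeleton and their corresponding $k$-faces are homotopic. As a simplicial set it is the $k$-th Postnikov section of $G$, and it has unique horn fillers above degree $k$ (see \cite[Section 3]{hen}).

By the dimension formula, the horn maps of $G$ are \'etale in degrees $>n$. So the homotopies between $k$-simplices form a manifold whose two end point maps to $G_k$ are \'etale. Consider the condition
\begin{itemize}
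\item[$(*_k)$] every point of $G_k$ has a neighborhood in which no two distinct simplices are homotopic.
\end{itemize}

\begin{lemma}\label{lem:trunc}
Condition $(*_k)$ holds for $k>n$. Whenever it holds, $\tau_kG$ is a source-$k$-connected Lie $k$-groupoid integrating $A$.
\end{lemma}

\begin{proof}
Homotopic simplices have the same horns, which gives the first claim. Under $(*_k)$, the neighborhoods in question are charts for $(\tau_kG)_k$, with transition maps given by the \'etale end point maps. So $G_k\to(\tau_kG)_k$ is \'etale, and the horn maps in degree $k$ are surjective submersions.

For $m>k$ we have $(\tau_kG)_m=(\tau_kG)(\Lambda[m,j])$. By induction this is a manifold, and $G_m\to G(\Lambda[m,j])\to(\tau_kG)(\Lambda[m,j])$ is surjective and \'etale. Hence the smooth structure does not depend on $j$, and all structure maps are smooth. Since $G\to\tau_kG$ is \'etale, it induces an isomorphism of algebroids. By naturality $\hol_{\tau_kG}$ is bijective in degrees $\le k$, and $\pi_{k+1}(\tau_kG)=0$. Now apply Proposition \ref{prop:fibre}.
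\end{proof}

Call an $n$-simplex \emph{spherical at $x$} if all its faces are $1_x$. The next lemma provides an exponential map on $\fz=\bigcup_x\fz_x\subset A_n$. It is uniform in $x$, although the dimension of $\fz_x$ may jump.

\begin{lemma}\label{lem:exp}
Let $x\in M$. Near $0_x$ there is a continuous map $e:\fz\to G_n$ such that $e(a)$ is spherical at the base point of $a$, its image $\theta e(a)$ is homotopic to $\underline a$, and:
\begin{enumerate}
\item $e(a)$ is a unit if and only if $a=0$;
\item if $g_\nu\to1_x$ are spherical, then for large $\nu$ we have $g_\nu=e(a_\nu)$ with $a_\nu\to0_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use stage $n$ of the proof of Theorem \ref{thm:model}, with $Y=Y^{n-1}$. Spherical simplices of $S(A)$, and homotopies between them, are simplices of $Y$, once their lower faces are lifted by units.

Consider the submersion $d_1:\cH_{G_n}\to Y_n$. By Lemma \ref{lem:transport}(1), the $G_n$-component of a vertical vector is sent into $\cB$ by $T\theta$. So this component lies in $\partial\V'_{n+1}$. But $\V'_{\ge n+1}$ is acyclic by (iii), hence $\partial\V'_{n+1}=0$. Therefore near $1_x$ there is a smooth map $r:Y_n\to G_n$ such that $g=r(d_1z)$ for all $(z,g)\in\cH_{G_n}$ near the unit. Degenerate homotopies show that $r\theta=\id$. Put $e(a)=r(\underline a)$.

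(1) Clearly $e(0)$ is a unit. Suppose that $a_\nu\to0_x$ are non-zero and that the $e(a_\nu)$ are units. We may assume that $a_\nu/|a_\nu|\to a\in\fz_x$. The curves $s\mapsto e(sa_\nu)$, $s\in[0,1]$, are closed. By construction $Y_n$ is a submanifold of $S_n(A)\times G_{n-1}^{n+1}$. So the velocities of these curves, divided by $|a_\nu|$, converge uniformly to $Tr(a\cdot\vol)=Tr(\eta_*a)=a\ne0$. This is impossible for closed curves in a chart.

(2) Let $\mathfrak a=\R\oplus\Omega(\Delta^n,\partial\Delta^n)$. Let $\mathfrak b\subset\Omega(\Delta^{n+1})$ consist of the forms that restrict to a constant function on the union of the faces $2,\dots,n+1$, and to an element of $\R\oplus\R\,\vol$ on face $1$. Restriction to face $0$ is a surjection $\mathfrak b\to\mathfrak a$. Its kernel is an extension of $\R\,\vol$ by $\Omega(\Delta^{n+1},\partial\Delta^{n+1})$, and it is acyclic by Stokes' theorem.

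The forms $\theta(g_\nu)$ have coefficients in $\mathfrak a$. By Lemma \ref{lem:kur} they lift to solutions $z_\nu\to1_x$ with coefficients in $\mathfrak b$. Such a solution is a homotopy from some $\underline{a_\nu}$ to $\theta(g_\nu)$. Hence $g_\nu=r(\underline{a_\nu})$ and $a_\nu\to0_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trunc}]
The first part is Lemma \ref{lem:trunc}. Call a sequence in $G_n$ \emph{bad} if it converges to a unit, and its terms are homotopic to units but are not units. Since $\theta$ is a weak equivalence, Lemma \ref{lem:exp} shows that the condition on $\bigcup_x\cN_x$ holds exactly when there is no bad sequence.

Suppose that a Lie $n$-groupoid $X$ integrates $A$. Theorems \ref{thm:iii} and \ref{thm:ii} give a refinement $Z\to G$ and a map $\Phi:Z\to X$ whose derivative is an isomorphism. A bad sequence would lift to a bad sequence in $Z_n$. Homotopic $n$-simplices of $X$ are equal, so $\Phi$ would send its terms to units. This is impossible, since $\Phi$ is a local diffeomorphism at each unit.

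Conversely, by Lemma \ref{lem:trunc} it suffices to produce a bad sequence when $(*_n)$ fails. In that case there are homotopic simplices $g_\nu\ne g_\nu'$ with a common limit $g$. Take the $\Lambda[n+1,n+1]$-horn of $s_0g_\nu$, and replace its face $0$ by $g'_\nu$. The new horns have fillers $z_\nu\to s_0g$. The last faces
\[ d_{n+1}s_0g_\nu=s_0d_ng_\nu\qquad\text{and}\qquad d_{n+1}z_\nu \]
are again homotopic and have a common limit. They are distinct for large $\nu$. Otherwise $s_0g_\nu$ and $z_\nu$ would have the same $\Lambda[n+1,0]$-horn, and they would coincide because that horn map is \'etale.

Repeat this $n$ times. The first sequence becomes $(s_0d_n)^ng_\nu$, which consists of units. The second sequence is then bad.
\end{proof}

\begin{cor}\label{cor:dense}
If $\partial:A_n\to A_{n-1}$ is injective over a dense subset of $M$, then $A$ is integrated by a Lie $n$-groupoid.
\end{cor}

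\begin{proof}
By Lemma \ref{lem:exp}(2), each unit has an open neighborhood $O\subset G_n$ in which $1_y$ is the only simplex spherical at $y$, whenever $\fz_y=0$. Let $g\in O$ be homotopic to a unit. The end point maps of homotopies are \'etale, so $g$ is a limit of simplices in $O$ that are homotopic to units $1_y$ with $\fz_y=0$. These simplices are units, hence so is $g$. Thus there is no bad sequence.
\end{proof}

For $n=1$ this is Debord's theorem \cite{deb}.

\section{Examples}

\begin{ep}[Tangent bundles]\label{ep:tm}
On points, $S(TM)$ is a singular complex of $M$. By Proposition \ref{prop:fibre}, a source fibre of $\tau_kG(TM)$ has the homotopy type of the $k$-connected cover of $M$, as a pointed space. For $M=S^2$ and $k=2$ this agrees with the gerbe computed in \cite{zhu}.

The pair groupoid $H$ of $S^k$ is source-$(k-1)$-connected. Let $X$ be the simplicial vector space $K(\R,k)$, a Lie $k$-groupoid with contractible source fibre. A volume form on $S^k$ is a morphism $\phi:TS^k\to\Lie X$. By Stokes' theorem $S(\phi)$ is non-zero on $\pi_k$, and $\hol_X$ is bijective. If $\Phi:Z\to X$ integrated $\phi$, then $\hol_X\,S(\phi)_*=\Phi_*\hol_Z$ would factor through $\pi_k(Z)=\pi_k(H)=0$. So $k$ cannot be replaced by $k-1$ in the hypothesis on $H$ in Theorem \ref{thm:ii}.
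\end{ep}

\begin{ep}[Periods]\label{ep:periods}
Let $\omega$ be a closed $(n+1)$-form on $M$. Adjoin to the de Rham algebra a generator $\xi$ of degree $n$ with $Q\xi=\omega$. This defines a Lie $n$-algebroid with $\fz_x=\R$. A null-homotopy of $\underline a$ consists of a map $f:(\Delta^{n+1},\partial\Delta^{n+1})\to(M,x)$ and a primitive of $f^*\omega$ which is $a\cdot\vol$ on one face and zero on the others. Such a primitive exists exactly when $\int f^*\omega=\pm a$, the sign being fixed by the face. So $\cN_x$ is the group of spherical periods of $\omega$.

Take $M=S^{n+1}\times S^{n+1}$ and periods $1$ and $\sqrt2$. Then $\cN_x=\Z+\sqrt2\,\Z$, and no Lie $n$-groupoid integrates $A$. Hence the bound $k>n$ in Theorem \ref{thm:trunc} is optimal for every $n$.
\end{ep}

\begin{ep}[Courant algebroids]
A Courant algebroid $E$ with anchor $\rho$ has a Lie $2$-algebroid with tangent complex $T^*M\xrightarrow{\rho^*}E\xrightarrow{\rho}TM$ \cite{roy}. It is always integrated by a finite-dimensional Lie $3$-groupoid. The obstruction to a Lie $2$-groupoid lies in the spaces $\fz_x=(\operatorname{im}\rho_x)^\circ$, and it vanishes if $\rho$ is surjective on a dense set. Exact Courant algebroids were integrated earlier in \cite{lbs,mt,sz}. We make no claim here about integrating the symplectic form.
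\end{ep}

\begin{ep}[Singular foliations]
A geometric resolution of a singular foliation carries a universal Lie $\infty$-algebroid \cite{lls}. Theorem \ref{thm:iii} integrates it to a finite-dimensional Kan simplicial manifold, in which all the simplicial identities hold. For such foliations this answers the existence question of \cite{ll}. If the resolution has length $n$, its last map is injective on sections, hence injective on a dense open set. So by Corollary \ref{cor:dense} the algebroid is integrated by a Lie $n$-groupoid.
\end{ep}

\end{document}
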